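\documentclass[12pt]{amsart}
\usepackage[margin=2.55cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,times,hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\fun}{\mathbf{1}}
\newcommand{\CR}{\mathrm{CR}}
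\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\QDM}{QDM}

\begin{document}

\title[Quantum Cohomology and the Minimal Model Program]{Quantum Cohomology Along the Minimal Model Program with Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety, and let $X'$ be a smooth variety obtained from $X$ by any number of steps of a minimal model program with ample scaling. The intermediate models may be singular. We prove that the big quantum $D$-module of $X'$ is a formal direct summand of that of $X$. It follows that the total Betti number of $X'$ is at most that of $X$, and that generic semisimplicity passes from $X$ to $X'$. The main step is to construct, without any toric or convexity hypothesis, a point on Givental's cone that has the support properties of a toric $I$-function.
\end{abstract}

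\maketitle

\section{Introduction}

Given a birational map $X \dashrightarrow X'$ between smooth projective varieties, it is natural to ask how the Gromov--Witten invariants of $X$ and $X'$ are related. For toric wall-crossings the answer comes from mirror symmetry. The mirror theorems of Coates--Corti--Iritani--Tseng \cite{CCIT:mirror,CCIT:applications} attach a hypergeometric $I$-function to each side of the wall, and the two $I$-functions can be compared directly. This is how the Crepant Transformation Conjecture was proved for toric complete intersections \cite{CIJ}. When the canonical class drops, one expects the quantum cohomology of $X$ to contain that of $X'$ as a direct summand \cite[\S1]{Iritani:discrepant}. We call this the Discrepant Transformation Conjecture.

The conjecture is known for toric wall-crossings, by work of Gonz\'alez--Woodward \cite{GW} and Iritani \cite{Iritani:discrepant}; see also Acosta--Shoemaker \cite{AS}. Iritani proved it for blow-ups along smooth centres \cite{Iritani:blowups}. Lee--Lin--Wang \cite{LLW} and Gu--Yu--Yu \cite{GYY} have treated local models of standard flips and simple variations of GIT quotient, and He--Sheshmani--Yau \cite{HSY} have studied quantum periods under threefold flips. Outside the toric setting, a result about one wall at a time does not go far towards the minimal model program. The program usually passes through singular varieties, and these have no quantum cohomology.

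In this paper we prove the conjecture whenever $X'$ is a smooth variety that occurs in a minimal model program for $X$ with scaling of an ample divisor. We assume nothing about the number of steps, the exceptional loci, or the singularities of the intermediate models. The result (Theorem~\ref{thm:main}) is a decomposition of big quantum $D$-modules
\[
\QDM(X) \cong \QDM(X') \oplus \mathcal{R}
\]
after a change of variables. It holds on the whole cohomology, including primitive and odd classes. As in \cite{Iritani:blowups}, it is formal in the variable $z$. One consequence makes no mention of Gromov--Witten theory (Corollary~\ref{cor:Hodge}):
\[
\sum_{p-q=j} h^{p,q}(X') \leq \sum_{p-q=j} h^{p,q}(X) \qquad \text{for all $j$.}
\]
For example, a Fano manifold has the largest total Betti number among all of its smooth birational contractions. We treat varieties rather than stacks, and we do not identify the complement $\mathcal{R}$ or address the integral and Stokes structures that appear in the refined conjecture of \cite{Iritani:discrepant}.

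The proof compares $X$ and $X'$ in one step. We glue the total spaces of $-K_X$ and $K_{X'}$ into a smooth projective variety $W$ with a $\CC^\times$-action. This variety carries a volume form with a double pole along $X$ and an effective divisor of zeroes $N$ (\S\ref{sec:cobordism}). Iritani's Fourier transforms (\S\ref{sec:Fourier}) produce the quantum $D$-modules of $X$ and $X'$ from that of $W$, but over different completions. In general the series for $X'$ make no sense in the completion that belongs to $X$. The trouble comes from curves of negative degree on $N$ and from curves of non-zero degree on $X$. A toric $I$-function controls both kinds. Its coefficients vanish away from a toric divisor whenever the degree on that divisor is negative, and it satisfies Batyrev's relations. In \S\ref{sec:I} we show that Givental's cone for $W$ always contains a point with these two properties. The volume form then bounds the difference between the two completions in terms of the grading, and the theorem follows (\S\ref{sec:decomposition}).

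The construction of $W$ is based on the description of flips as variations of $\CC^\times$-quotient, due to Reid, Thaddeus and W{\l}odarczyk \cite{Reid,Thaddeus,Wlodarczyk}. The use of a master space and its Fourier transforms follows \cite{Iritani:blowups}. Comparing completions by means of a grading is reminiscent of McLean's work on birational Calabi--Yau manifolds \cite{McLean}. We give the sources of the other techniques where they are used.

We close by fixing notation. Varieties are complex, cohomology has complex coefficients, and curve classes are taken modulo numerical equivalence. A class in $H^k$ has degree $k/2$. We set $\deg z=1$ and $\deg Q^\delta = c_1\cdot\delta$, and the coordinate dual to a class $\phi$ has degree $1-\deg\phi$ and the parity of $\phi$. Rings of power series in Novikov variables are completed in the graded sense, so their elements are finite sums of homogeneous series. To work \emph{modulo $Q$} is to discard all $Q^\delta$ with $\delta\neq0$.

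Let $Y$ be a smooth projective variety, possibly with a torus action. An \emph{input} is an even series $t$ of degree $1$, with coefficients in $H^\bullet(Y)[z]$ and without constant term. Givental's cone $\cL_Y$ consists of the points
\[
f_Y(t) = z+t(z)+\sum_{\delta,n,i}\frac{Q^\delta}{n!}
\Big\langle t(-\psi),\dots,t(-\psi),\frac{\phi_i}{z-\psi}\Big\rangle^Y_{0,n+1,\delta}\phi^i
\]
where $\{\phi_i\}$ and $\{\phi^i\}$ are dual bases. Let $M_Y(\tau)=1+O(z^{-1})$ be the fundamental solution of the quantum connection, so that $M_Y(\tau)\alpha$ is the derivative of $f_Y(\tau)$ in the direction $\alpha$. The tangent space to $\cL_Y$ at a point $f$ is $T_f = M_Y(\tau)H^\bullet(Y)[z]$ for a unique $\tau$, which we call the \emph{base point} of $f$. We have $f\in zT_f$, and $zT_f$ lies in $\cL_Y$: see \cite{Givental} and \cite[Appendix~B]{CCIT:twisted}.

\section{Shift Operators and Fourier Transforms}
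\label{sec:Fourier}

Let $\TT=\CC^\times$ and write $H^\bullet_\TT(\mathrm{pt})=\CC[\lambda]$. In this section $W$ is a smooth projective $\TT$-variety with two fixed divisors $X$ and $X'$, whose normal bundles have weights $1$ and $-1$. The letter $Y$ stands for either $X$ or $X'$, and $F$ for a connected component of $W^\TT$.

\subsection{Monomials and Kirwan Maps}

An equivariant divisor class $\zeta$ restricts to $\wt_F(\zeta)\lambda$ at a point of $F$. Define a curve class $d_F$ by $\zeta\cdot d_F=\wt_X(\zeta)-\wt_F(\zeta)$, and put $d=d_{X'}$. The classes $d_F$ and $d-d_F$ are represented by chains of orbit closures. They are non-zero if $F\neq X$ and if $F\neq X'$, respectively. Note that $[X]\cdot d_F=1$ for $F\neq X$.

Let $S$ be a variable of degree $1$. For a monomial $\bm=Q^\delta S^k$, with $\delta$ any curve class on $W$ and $k\in\ZZ$, set
\[
\zeta\cdot\bm=\zeta\cdot\delta+k\wt_X(\zeta), \qquad \partial_\zeta\bm=(\zeta\cdot\bm)\,\bm.
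\]
Thus $\deg\bm=c_1^\TT(W)\cdot\bm$ and $\partial_\lambda=S\,\partial/\partial S$.

Let $C_X$ be the open cone of equivariant ample classes with $\wt_X>0>\wt_F$ for all $F\neq X$. Let $C_{X'}$ be the cone of those with $\wt_F>0>\wt_{X'}$ for all $F\neq X'$. These are the GIT chambers with quotients $X$ and $X'$. Write $\Gamma_Y$ for the monoid of monomials that are non-negative on $C_Y$.

The restriction $H^\bullet_\TT(W)\to H^\bullet(Y)[\lambda]$ is surjective \cite{Kirwan}. The Kirwan map $\kappa_Y\colon H^\bullet_\TT(W)\to H^\bullet(Y)$ restricts a class to $Y$ and then sets $[Y]|_Y=c_1(N_{Y/W})\pm\lambda$ equal to zero. We identify the Novikov variable of a curve class $\beta$ on $Y$ with the monomial $\bm\in\Gamma_Y$ such that $\zeta\cdot\bm=\kappa_Y(\zeta)\cdot\beta$ for all $\zeta$. Distinct classes $\beta$ give distinct monomials.

\subsection{The Reduction Theorem}

The shift operator \cite{OP,BMO} acts on localized equivariant classes by
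\[
(\cS f)|_F = Q^{d_F}\prod_{\rho+w\lambda}
\frac{\prod_{a\leq 0}(\rho+w\lambda+az)}{\prod_{a\leq -w}(\rho+w\lambda+az)}\; f|_F(\lambda-z)
\]
where $\rho+w\lambda$ runs over the equivariant Chern roots of the normal bundle of $F$. The \emph{Fourier transform} of $f$ is
\[
\sF_Y(f)=\sum_{k\in\ZZ}S^k\,\kappa_Y(\cS^{-k}f).
\]
It is immediate from the definitions that
\begin{equation}
\label{eq:intertwine}
\sF_Y(\cS f)=S\,\sF_Y(f), \qquad
\sF_Y\big((z\partial_\zeta+\zeta)f\big)=\big(z\partial_\zeta+\kappa_Y(\zeta)\big)\sF_Y(f).
\end{equation}
Let $\sigma=(\sigma_a)$ be finitely many graded variables, and put $\cM=H^\bullet_\TT(W)[z][\![Q,\sigma]\!]$. Let $\theta\in\cM$ be an input that does not depend on $z$.

\begin{thm}[{Iritani \cite[\S2 and Theorem~1.13]{Iritani:blowups}}]
\label{thm:reduction}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item The coefficients of $M_W(\theta)$ are rational in $\lambda$ and $z$, and regular at $\lambda=0$. The operator $\bS=M_W(\theta)^{-1}\cS M_W(\theta)$ preserves $\cM$, and so does $Q^d\bS^{-1}$.
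\item The series $z\,\sF_Y(M_W(\theta)1)$ is supported on $\Gamma_Y$ and lies on $\cL_Y$.
\end{enumerate}
\end{thm}

Differentiate (2) with respect to $\theta$. We obtain an input $\tau_Y\in H^\bullet(Y)[\![\Gamma_Y,\sigma]\!]$ and a continuous, degree-preserving, $\CC[z][\![Q,\sigma]\!]$-linear map
\[
\Psi_Y\colon\cM\to H^\bullet(Y)[z][\![\Gamma_Y,\sigma]\!]
\qquad\text{with}\qquad
\sF_Y\big(M_W(\theta)x\big)=M_Y(\tau_Y)\Psi_Y(x).
\]
Modulo the non-trivial monomials in $\Gamma_Y$ we have $\tau_Y\equiv\kappa_Y(\theta)$ and $\Psi_Y\equiv\kappa_Y$. By \eqref{eq:intertwine}, $\Psi_Y\bS=S\Psi_Y$. Also $\Psi_Y$ carries the quantum connection of $W$ to the pulled-back quantum connection of $Y$:
\[
z\nabla_\zeta=z\partial_\zeta+\big(\kappa_Y(\zeta)+\partial_\zeta\tau_Y\big)\star_{\tau_Y},
\qquad
z\nabla_{\sigma_a}=z\partial_{\sigma_a}+(\partial_{\sigma_a}\tau_Y)\star_{\tau_Y}.
\]
In particular $\Psi_Y(\lambda x)=z\nabla_\lambda\Psi_Y(x)$.

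Modulo $Q$ we have $M_W(\theta)\equiv e^{\theta/z}$, and $\cS f$ depends only on $f|_X$. So for $\alpha\in H^\bullet_\TT(W)$:
\begin{equation}
\label{eq:leading}
\bS\alpha\equiv[X]\alpha \bmod (Q,\sigma,z),
\qquad\text{and}\qquad
\bS\alpha\equiv0 \bmod Q \quad\text{if $\alpha|_X=0$.}
\end{equation}

\section{Adjoint Models and Their Cobordisms}
\label{sec:cobordism}

Let $\varphi\colon X\dashrightarrow X'$ be a birational contraction between smooth projective varieties; this means that $\varphi^{-1}$ contracts no divisor. Fix a common resolution, with maps $p$ to $X$ and $q$ to $X'$. For an $\RR$-divisor $D$ on $X$, put $e(D)=p^*D-q^*\varphi_*D$. This divisor is $q$-exceptional.

\begin{defn}
We say that $X'$ is an \emph{adjoint model} of $X$ if there is an ample $\RR$-divisor $A$ on $X$ such that $\varphi_*(K_X+A)$ is nef and $e(K_X+A)$ is effective.
\end{defn}

\subsection{Example 1: the minimal model program with scaling}

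Let $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ be a $K_X$-minimal model program with scaling of an ample divisor $H$ \cite{BCHM}, with thresholds $t_1\geq t_2\geq\cdots>0$. The transform of $K_X+t_iH$ is nef on $X_i$, and each of the first $i$ steps is non-positive for this divisor. So every smooth $X_i$ is an adjoint model of $X$, with $A=t_iH$.

\subsection{Example 2: Fano manifolds}
\label{sec:Fano}

If $X$ is Fano then every smooth birational contraction $X'$ of $X$ is an adjoint model. Indeed, let $H'$ be ample on $X'$ and put $D=p_*q^*H'$. Then $\varphi_*D=H'$, and $e(D)$ is effective by the Negativity Lemma \cite[Lemma~3.39]{KM}. Take $A=-K_X+\epsilon D$ with $\epsilon>0$ small.

\subsection{The Cobordism}

\begin{prop}
\label{prop:cobordism}
Let $X'$ be an adjoint model of $X$. There is a smooth projective $\TT$-variety $W$ that contains $X$ and $X'$ as fixed divisors with normal weights $1$ and $-1$, such that
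\begin{equation}
\label{eq:c1}
c_1^\TT(W)=2[X]-N-\lambda.
\end{equation}
Here $N$ is an effective $\TT$-invariant divisor with simple normal crossings support, disjoint from $X$ and $X'$.
\end{prop}

\begin{proof}
Let $B$ be the sum of the $\varphi$-exceptional prime divisors, and let $H$ be the strict transform of an ample divisor on $X'$. Every $p_*e(D)$ is supported on $B$, and $p_*e(B)=B$. Replace $A$ by $A+\epsilon B+\epsilon'H$ with $0<\epsilon'\ll\epsilon\ll1$. Then $\varphi_*(K_X+A)$ is ample and $p_*e(K_X+A)$ is positive along every component of $B$. These conditions are open. So we may take $A$ rational, and they also hold for $tK_X+A$ with $t$ near $1$. For such $t$ the Negativity Lemma shows that $e(tK_X+A)$ is effective.

Fix a rational volume form $\varpi$, with divisors $K_X$ and $K_{X'}$, and a large and divisible integer $m$. Regard $V_j=H^0(X,mA+jK_X)$ as a space of rational functions. Then
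\[
V_j\subset H^0\big(X',\varphi_*(mA+jK_X)\big),
\]
with equality for $j=m-1$ and $j=m$. Let $V=\bigoplus_{j=0}^mV_jx^j\subset\CC(X)(x)$. Let $W_0$ be the projective variety defined by this linear system, with $\TT$ scaling $x$. For non-zero $s\in V_0$ and $s'\in V_m$, the corresponding affine charts have coordinate rings
\[
\CC[V/s]=\bigoplus_{j\geq0}H^0(X_s,jK_X)x^j,
\qquad
\CC[V/s'x^m]=\bigoplus_{j\geq0}H^0(X'_{s'},-jK_{X'})x^{-j}.
\]
In each case the left side is contained in the right side. Equality holds because $V_0$ and $V_1$ are very ample on $X$, and $V_m$ and $V_{m-1}$ are very ample on $X'$. Thus $W_0$ contains as open subsets the total space $U$ of $-K_X$ and the total space $U'$ of $K_{X'}$. Their zero sections are disjoint fixed divisors with opposite normal weights, and we let $X$ have weight $1$. Let $W\to W_0$ be an equivariant projective resolution that is an isomorphism over $U\cup U'$, such that the complement of $U\cup U'$ is a simple normal crossings divisor.

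Consider $\Omega=d(x^{-1})\wedge\varpi$. Locally on $X$ or on $X'$ write $\varpi=g\varpi_0$, where $\varpi_0$ generates the canonical bundle. Then $y=g/x$ is a fibre coordinate on the canonical bundle, and $\Omega=dy\wedge\varpi_0$. So $\Omega$ is regular and nowhere zero on the total spaces of $K_X$ and $K_{X'}$, and its divisor on $U$ is $-2X$. On $W$ we have $\operatorname{div}\Omega=N-2X$, with $N$ supported outside $U\cup U'$.

Let $E$ be a prime divisor of $W$ outside $U\cup U'$. The $\PP^1$-bundle $\PP(K_X\oplus\cO)$ is the union of $U$ and the total space of $K_X$. The valuation of $E$ has no centre on $U$, so it has a centre on the total space of $K_X$, where $\Omega$ is regular. Hence $N$ is effective. Finally $\Omega$ is a $\TT$-eigenvector, so \eqref{eq:c1} holds up to a multiple of $\lambda$. Restricting to a point of $X'$ determines the multiple.
\end{proof}

\section{$I$-Functions Without Toric Geometry}
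\label{sec:I}

Let $W$ be as in Proposition~\ref{prop:cobordism}. Put $E_1=X$, and let $E_2,\dots,E_k$ be the components of $N$. Fix an integral ample class $\omega$ on $W$.

Let $H\subset H^\bullet_\TT(W)$ be the space of classes of degree at most $\dim W$ whose restriction to $X$ does not involve $\lambda$. Since restriction to $X$ is surjective, $H$ generates $H^\bullet_\TT(W)$ over $\CC[\lambda]$. Every class of degree at most $\dim W$ lies in $H$ modulo multiples of $[X]$, so both Kirwan maps are surjective on $H$. Choose a homogeneous basis $\{\phi_a\}$ of $H$, with coordinates $\sigma_a$, and write $\sigma=\sum_a\sigma_a\phi_a$.

Let $G$ be the Hodge group of the sum of the rational cohomology groups of $W$, of its fixed components, and of the intersections of the $E_i$. It acts on all of the cohomology groups below, and on the $\sigma_a$. Gromov--Witten invariants are $G$-invariant, because virtual classes are algebraic.

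If $W$ is toric then the coefficient of $Q^\delta$ in its $I$-function contains the factor
\[
\frac{\prod_{a\leq0}([E]+az)}{\prod_{a\leq E\cdot\delta}([E]+az)}
\]
for each toric divisor $E$ \cite[\S2]{CCIT:applications}. This is divisible by $[E]$ when $E\cdot\delta<0$. Our first result is a substitute for this divisibility.

\subsection{Removing Curves of Negative Degree}

\begin{prop}
\label{prop:positive}
There is a $G$-invariant input $t\in\cM$, with $t\equiv\sigma$ modulo $Q$, that has the following property. If a fixed component $F$ is disjoint from $E_1,\dots,E_j$, then every $Q^\delta$ that occurs in $f_W(t)|_F$ satisfies $E_i\cdot\delta\geq0$ for $1\leq i\leq j$.
\end{prop}

The idea is that degrees are non-negative in relative Gromov--Witten theory. We model the relative theory by root stacks, as in \cite{ACW,TY}. We then remove the roots one at a time, using the triangularity of the relative/absolute correspondence \cite{MP,HLR}.

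\begin{proof}
\emph{Step 1: truncation.} Let $\Lambda_m$ be the quotient of $\CC[\![Q,\sigma]\!]$ by the monomials $Q^\delta\sigma^a$ with $\omega\cdot\delta+|a|>m$. Inputs over $\Lambda_m$ form a finite-dimensional vector space, and those with the required properties form an algebraic subset. Since $\CC$ is uncountable, an inverse sequence of non-empty complex algebraic sets has non-empty limit. So we may fix $m$ and work over $\Lambda_m$. Choose $\mu\geq2$ such that $|E_i\cdot\delta|\leq\mu$ for all $i$ and all effective $\delta$ with $\omega\cdot\delta\leq m$.

\smallskip
\emph{Step 2: root stacks.} Let $r_1,\dots,r_k>\mu$ be distinct primes. Let $W_j$ be the stack obtained from $W$ by taking the $r_i$th root of $E_i$ for each $i\leq j$, so that $W_0=W$. We work over
\[
\Lambda=\Lambda_m[y_1^{\pm1},\dots,y_k^{\pm1}], \qquad \deg y_i=1-1/r_i.
\]
As Novikov variable for $W_j$ we use $Q_j^\delta=Q^\delta\prod_{i\leq j}y_i^{-E_i\cdot\delta}$, which has degree $c_1(W_j)\cdot\delta$. Let $\fun_i$ be a non-zero multiple, fixed in Step~4, of the unit class on the sector of age $1/r_i$ over $E_i$. We construct $G$-invariant even elements $t_j\in H^\bullet_{\CR,\TT}(W_j)[z]\otimes\Lambda$ of degree $1$, for $j=k,\dots,0$, such that:
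\begin{enumerate}[(a)]
\item $t_j\equiv\sigma+\sum_{i\leq j}y_i\fun_i$ modulo $Q$;
\item when written in terms of $Q_j$, the element $t_j$ is polynomial in $y_1,\dots,y_j$, and the exponents of the other $y_i$ are bounded below independently of $r_1,\dots,r_k$;
\item $f_{W_{j-1}}(t_{j-1})|_F=f_{W_j}(t_j)|_F$ whenever $F$ is disjoint from $E_1,\dots,E_j$.
\end{enumerate}
The terms $y_i\fun_i$ are not nilpotent. But $\deg y_i>0$, so by the dimension constraint only finitely many of these insertions contribute to any one coefficient of the series below. We start from $t_k=\sigma+\sum_iy_i\fun_i$, and suppose that $t_j$ has been constructed.

\smallskip
\emph{Step 3: two degenerations.} Let $D\subset W_{j-1}$ be the preimage of $E_j$. Deformation to the normal cone degenerates $W_{j-1}$ to $W_{j-1}\cup_DP$, where $P=\PP(N_D\oplus\cO)$. The divisor $D$ specializes to the section $D_0\subset P$ that is disjoint from the double locus. Taking the $r_j$th root of this family of divisors gives a degeneration of $W_j$ to $W_{j-1}\cup_DP'$, where $P'$ is the root stack of $P$ along $D_0$. Thus the two degenerations have the same first component and different caps $P$ and $P'$. The bundle $N_D$ is pulled back from $E_j$, so all contact orders are integers.

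Write $t_j=s+s'$, where $s'$ is the part on sectors that are twisted along $E_j$. We regard $s$ as a class on $W_{j-1}$, and look for $t_{j-1}$ in the form
\[
t_{j-1}=s+\iota_*\gamma, \qquad \gamma\in\bigoplus_{l=0}^{\mu-1}H^\bullet_{\CR,\TT}(D)z^l\otimes\Lambda
\]
where $\iota$ is the inclusion of $D$. Extend $s$ to both degenerations by pull-back. Extend $s'$ and $\iota_*\gamma$ along the family of divisors, so that they specialize into the caps. A class pushed forward from $F$ specializes into the first component.

We apply the degeneration formula \cite[Theorem~0.4.1]{AF}; its construction and proof are $\TT$-equivariant. In genus zero it is a sum over bipartite trees. Root each tree at the vertex that carries the class from $F$, and sum over the subtrees that lie beyond an edge. A vertex in the first component that meets $D$ has non-zero curve class, and its contact orders are at most $\mu$. So these sums are tuples $a=(a_n)$ and $b=(b_n)$ of elements of $H^\bullet_{\CR,\TT}(D)\otimes\Lambda$, indexed by contact orders $1\leq n\leq\mu$. Here $a$ counts subtrees that begin in the first component, and $b$ counts those that begin in the cap. They satisfy
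\begin{align}
\label{eq:trees1}
a&=\mathsf{A}(b), & b&=\mathsf{B}'(a) && \text{for $W_j$,}\\
\label{eq:trees2}
a&=\mathsf{A}(b), & b&=\mathsf{B}(\gamma,a) && \text{for $W_{j-1}$.}
\end{align}
The functions $\mathsf{A}$, $\mathsf{B}'$ and $\mathsf{B}$ are generating functions for connected relative invariants of the first component, of $P'$, and of $P$. One relative marking is the output and the others carry $b$ or $a$, with the gluing multiplicities included. A vertex of class $\beta$ is weighted by $Q_j$ raised to the image of $\beta$ in $W$. In $\mathsf{B}$ there is a further weight $y_j^{D_0\cdot\beta}$, which converts $Q_j$ into $Q_{j-1}$.

Since $\mathsf{A}\equiv0$ modulo $Q$, each system has a unique solution. The two sides of (c) are the same function of $s$ and $b$, given by the root vertex. Let $(a,b)$ solve \eqref{eq:trees1}. To achieve (c) it suffices to find $\gamma$ with $\mathsf{B}(\gamma,a)=b$, for then $(a,b)$ also solves \eqref{eq:trees2}.

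\smallskip
\emph{Step 4: fibre classes.} Modulo $Q$, only curves in the fibres of the caps contribute. We claim that
\begin{equation}
\label{eq:caps}
\mathsf{B}(0,0)\equiv(y_j,0,\dots,0)\equiv\mathsf{B}'(0) \mod Q.
\end{equation}
Insertions of $\sigma$ factor out of such invariants, and so contribute zero by the String Equation. Suppose that there are $p_i$ insertions of $\fun_i$. The output with contact order $n$ has Chen--Ruan degree
\[
1-n-\sum_{i<j}p_i(1-1/r_i)\quad\text{for $P$},
\qquad
1-n/r_j-\sum_{i\leq j}p_i(1-1/r_i)\quad\text{for $P'$},
\]
and this must be non-negative. For $P$ it follows that $n=1$ and that there are no insertions, which gives $y_j$. For $P'$ there is at most one insertion. Since $p_j\equiv n \bmod r_j$ and $n<r_j$, we get $p_j=n=1$. These curves are the fibres of $P'$, and they contribute a non-zero multiple of $y_j$. We scale $\fun_j$ so that the multiple is $1$. This proves \eqref{eq:caps}.

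Next let $L$ be the linearization of $\gamma\mapsto\mathsf{B}(\gamma,0)$ at $\gamma=0$, taken modulo $(Q,\sigma)$. Grade its source by giving $\alpha z^l$ the degree $\deg\alpha+l$. Grade its target by giving a class $\alpha$ with contact order $n$ the degree $\deg\alpha+n-1$. Write $L=\operatorname{diag}(y_j^n)(L_0+L_1)$, where $L_0$ comes from invariants with no insertions $\fun_i$. Then $L_0$ preserves the grading. The operator $L_1$ is polynomial in $y_1,\dots,y_{j-1}$ and lowers the grading by at least $2/3$.

The moduli space that defines the $n$th component of $L_0$ parametrizes $n$-fold covers of a fibre, with one relative marking and one marking on $D_0$. It has virtual dimension $n-1$ over the relevant sector of $D$. So the $n$th component of $L_0(\alpha z^l)$ vanishes for $n>l+1$. For $n=l+1$ it is $\alpha$ times a fibre integral. As $P$ is pulled back from the coarse space of $D$, this integral is a non-zero rational multiple of the relative invariant
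\[
\big\langle\tau_{n-1}(\mathrm{pt})\mid n\big\rangle^{(\PP^1,\infty)}=1/n!
\]
of \cite{MP,HLR}. Hence $L_0$ is triangular and invertible. The gradings are bounded below, so $L_0+L_1$ is invertible too, and its inverse is polynomial in $y_1,\dots,y_{j-1}$.

\smallskip
\emph{Step 5: solving for $\gamma$.} By \eqref{eq:caps}, $\mathsf{B}(0,a)\equiv b$ modulo $Q$. The ideal $(Q,\sigma)$ is nilpotent and $L$ is invertible. So successive approximation gives a unique $\gamma\equiv0$ modulo $Q$ with $\mathsf{B}(\gamma,a)=b$. By uniqueness, $t_{j-1}$ is even, $G$-invariant and of degree $1$. It satisfies (a) and (c).

No negative powers of $y_1,\dots,y_{j-1}$ have been introduced. New negative powers of $y_j$ come only from $L^{-1}$, from the weights of cap vertices with non-zero image in $W$, and from the change from $Q_j$ to $Q_{j-1}$. Each of these has exponent at least $-\mu$. In any non-zero term, the number of such factors and the number of nilpotent coefficients of $t_j$ are bounded in terms of $m$. This proves (b).

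\smallskip
\emph{Step 6: conclusion.} Suppose that $\prod_iy_i^{p_i}$ occurs in $t_0$. Since $t_0$ has degree $1$ and $W_0$ is a variety, the sum $\sum_ip_i(1-1/r_i)$ lies in $\frac12\ZZ$ and is bounded above independently of the $r_i$. By (b), the $|p_i|$ are then bounded independently of the $r_i$. But $r_i$ divides $p_i$, because the $r_i$ are distinct odd primes. So for large $r_i$ the input $t=t_0$ does not involve the $y_i$.

Let $F$ be disjoint from $E_1,\dots,E_j$. By (c), $f_W(t)|_F=f_{W_j}(t_j)|_F$. By (b), the right side contains no negative powers of $y_1,\dots,y_j$ when written in terms of $Q_j$. The left side is a series in $Q^\delta=Q_j^\delta\prod_{i\leq j}y_i^{E_i\cdot\delta}$ whose coefficients do not involve the $y_i$. The result follows.
\end{proof}

\subsection{The Batyrev Relation}

Put
\[
\cD=\partial_{[X]}+z^{-1}\big([X]-\cS\big).
\]
Toric $I$-functions satisfy $\cD f=0$, and Iritani used flows generated by shift operators to reprove the toric mirror theorem \cite{Iritani:shift}. We now solve this equation on $\cL_W$ by following the flow of $-\cD$ to infinite time.

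\begin{prop}
\label{prop:Batyrev}
There is a $G$-invariant input $t\in\cM$, with $t\equiv\sigma$ modulo $Q$, such that $f=f_W(t)$ satisfies $\cD f=0$ and every $Q^\delta$ that occurs in $f|_{X'}$ satisfies $N\cdot\delta\geq0$.
\end{prop}

\begin{proof}
Let $f$ be any point of $\cL_W$. The Divisor Equation gives $(\partial_{[X]}+[X]/z)f\in T_f$. Theorem~\ref{thm:reduction}(1) gives $\cS f/z\in T_f$, since $f\in zT_f$. So $\cD$ defines a vector field on $\cL_W$. In terms of inputs it is $\Xi(t)=[\cD f_W(t)]_+$, the polynomial part in $z$. The coefficient of $\bm=Q^\delta\sigma^a$ in $\Xi(t)$ is a linear function of the coefficient $t_\bm$, plus a polynomial in coefficients of lower order. Here the order of $\bm$ is $\omega\cdot\delta+|a|$. Each $t_\bm$ lies in a finite-dimensional space.

We can therefore solve $dt/ds=-\Xi(t)$ for all real $s$, starting from the input of Proposition~\ref{prop:positive}. Each $t_\bm(s)$ is a finite linear combination of functions $s^je^{cs}$. The solution is $G$-invariant. It remains congruent to $\sigma$ modulo $Q$, because $\sigma|_X$ does not involve $\lambda$ and so $\cD(ze^{\sigma/z})\equiv0$.

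The point $f(s)=f_W(t(s))$ satisfies $df/ds=-\cD f$. On a component $F\neq X$ we have $[X]|_F=0$ and $[\partial_{[X]},\cS]=\cS$, and $\cS$ is divisible by $Q^{d_F}$. Hence
\begin{equation}
\label{eq:flow}
f(s)|_F=e^{\cS/z}\,e^{-s\partial_{[X]}}\,e^{-\cS/z}f(0)|_F.
\end{equation}
By Proposition~\ref{prop:positive} with $j=1$, the coefficients of \eqref{eq:flow} are polynomials in $e^{-s}$.

Let $n\geq0$ and $h=\cS^{-n}f(s)$. By Theorem~\ref{thm:reduction}(1), $h$ is regular at $\lambda=0$. Take the residue at $\lambda=0$ of the localization formula for $\int_W\alpha h$, with $\alpha\in H^\bullet_\TT(W)$. This gives
\[
\int_X\kappa_X(\alpha)\,\kappa_X(h)=-\sum_{F\neq X}\operatorname*{Res}_{\lambda=0}\int_F\frac{\alpha h}{e_\TT(N_{F/W})}.
\]
As $\kappa_X$ is surjective, the coefficients of $\kappa_X(h)$ are also polynomials in $e^{-s}$. Write $u=[X]|_X$, so that $H^\bullet_\TT(X)=H^\bullet(X)[u]$. Then $n!\,z^n\kappa_X(h)$ is the value of $f(s)|_X$ at $u=nz$.

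We claim that every $t_\bm(s)$ is a polynomial in $e^{-s}$. Suppose not, and take a counterexample $\bm$ of least order. Let $b\neq0$ be the coefficient in $t_\bm(s)$ of a function $s^je^{cs}$ that is not a non-negative integer power of $e^{-s}$. The difference $f_\bm(s)-t_\bm(s)$ depends only on coefficients of lower order, so $b$ is also the coefficient of this function in $f_\bm(s)$. Therefore $b|_F=0$ for all $F\neq X$, and $b|_X$ vanishes at $u=nz$ for all $n\geq0$. But $b|_X$ is a polynomial in $u$. So $b=0$, which is a contradiction.

Thus $t=\lim_{s\to\infty}t(s)$ exists, and $\cD f_W(t)=0$. By \eqref{eq:flow}, $f_W(t)|_{X'}=e^{\cS/z}f^\circ$, where $f^\circ$ is the part of $f(0)|_{X'}$ with $[X]\cdot\delta=0$. Proposition~\ref{prop:positive} with $j=k$ shows that $N\cdot\delta\geq0$ throughout $f^\circ$. The operator $\cS$ preserves this condition on $X'$, because $N\cdot d=0$.
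\end{proof}

From now on $f$ is the point given by Proposition~\ref{prop:Batyrev}, and $\theta$ is its base point. We use this $\theta$ in \S\ref{sec:Fourier}. Define $x_a\in\cM$ by $\partial_{\sigma_a}f=M_W(\theta)x_a$. Modulo $Q$ we have $\theta\equiv\sigma$ and $x_a\equiv\phi_a$. Put
\[
\Gamma_+=\{\bm\in\Gamma_{X'} : [X]\cdot\bm=0,\ N\cdot\bm\geq0\},
\qquad
B=\CC[z][\![\Gamma_+,\sigma]\!].
\]
The ring $B$ contains the Novikov ring of $X'$, because $\kappa_{X'}$ kills $[X]$ and $N$.

\begin{cor}
\label{cor:support}
The series $\tau_{X'}-S$ and $\Psi_{X'}(x_a)$ have coefficients in $B$.
\end{cor}

\begin{proof}
The series $I=\sF_{X'}(f)$ lies on $\cL_{X'}$ and has base point $\tau_{X'}$. It is computed from $f|_{X'}$, and $N$ has degree zero on $S$ and on $Q^d$. So its monomials have non-negative degree on $N$. By \eqref{eq:intertwine}, the equation $\cD f=0$ becomes $z\partial_{[X]}I=SI$. Hence $g=e^{-S/z}I$ is killed by $\partial_{[X]}$, and so is supported on $\Gamma_+$. By the String Equation, $g$ is a point of $\cL_{X'}$ with base point $\tau_{X'}-S$. This base point is therefore defined over $B$, and so is
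\[
\Psi_{X'}(x_a)=M_{X'}(\tau_{X'}-S)^{-1}\partial_{\sigma_a}g. \qedhere
\]
\end{proof}

\section{A Decomposition Theorem for Adjoint Models}
\label{sec:decomposition}

\subsection{Two Completions}

Fix $0<\epsilon<1/2$ and put $c=\omega\cdot d-2\epsilon>0$. Define two additive functions on monomials by
\[
v(Q^\delta S^k)=\omega\cdot\delta+\epsilon k,
\qquad
v'(Q^\delta S^k)=\omega\cdot\delta+(c+\epsilon)k.
\]
They are given by classes in $C_X$ and $C_{X'}$ respectively. Extend them to the remaining variables by
\[
v'(z)=v'(\sigma_a)=e, \qquad v(z)=e+c, \qquad v(\sigma_a)=e+c\deg\sigma_a,
\]
where $e$ is so large that all of these numbers exceed $\epsilon$.

If $Q^\delta S^k\in\Gamma_+$ then \eqref{eq:c1} gives $\deg(Q^\delta S^k)\leq-k$. Hence
\begin{equation}
\label{eq:key}
v(\bm)\geq v'(\bm)+c\deg\bm
\qquad\text{for every monomial $\bm$ of $B$.}
\end{equation}
This inequality is the purpose of \S\ref{sec:cobordism} and \S\ref{sec:I}.

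Let $R$ be the ring of series in the monomials $\bm=Q^\delta S^k\sigma^az^l$ in which $v(\bm)\to\infty$. Here $\delta$ and $k$ are arbitrary, and $a$ and $l$ are non-negative. The function $v$ defines a valuation, for which $R$ is complete. Let $\hM$ be the $R$-module of such series with coefficients in $H^\bullet_\TT(W)$. It contains $\cM$, and $\bS$ extends to a continuous $R$-linear automorphism of it. Define $R'$ and $\hM'$ in the same way, using $v'$. We have $\CC[z][\![\Gamma_X,\sigma]\!]\subset R$ and $\CC[z][\![\Gamma_{X'},\sigma]\!]\subset R'$, and in each case the non-trivial monomials have positive valuation. By \eqref{eq:key} we also have $B\subset R$.

\begin{lem}
\label{lem:division}
The maps $\Psi_X$ and $\Psi_{X'}$ induce isomorphisms
\[
\hM/(\bS-S)\hM\cong H^\bullet(X)\otimes R,
\qquad
\hM'/(\bS-S)\hM'\cong H^\bullet(X')\otimes R'.
\]
\end{lem}

\begin{proof}
The map $\Psi_X$ extends continuously to $\hM$ and kills $(\bS-S)\hM$. Let $e_i\in H^\bullet_\TT(W)$ lift a basis of $H^\bullet(X)$. The $\Psi_X(e_i)$ form an $R$-basis of $H^\bullet(X)\otimes R$, so it is enough to show that the $e_i$ generate the quotient.

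Any $\alpha\in H^\bullet_\TT(W)$ can be written as $\sum_ic_ie_i+[X]\alpha_1+\alpha_2$ with $c_i\in\CC$ and $\alpha_2|_X=0$. We have
\[
[X]\alpha_1=(\bS-S)\alpha_1+\big(S\alpha_1+[X]\alpha_1-\bS\alpha_1\big),
\qquad
\alpha_2=-(\bS-S)S^{-1}\alpha_2+S^{-1}\bS\alpha_2.
\]
By \eqref{eq:leading}, the last term in each formula has valuation at least $\epsilon$. Apply these formulas to every coefficient of an element of $\hM$, and repeat on the remainder. The process converges, and this proves the first statement. The second follows by reversing the $\TT$-action, which replaces $\bS$ and $S$ by $Q^d\bS^{-1}$ and $Q^dS^{-1}$.
\end{proof}

\begin{lem}
\label{lem:extension}
The map $\Psi_{X'}$ extends to a continuous surjection $\hM\to H^\bullet(X')\otimes R$ that kills $(\bS-S)\hM$.
\end{lem}

\begin{proof}
Give $H^\bullet(X')\otimes R$ the valuation $w(\bm\phi)=v(\bm)+c\deg\phi$. By \eqref{eq:key}, a homogeneous vector of degree $j$ with coefficients in $B$ has valuation at least $cj$. Likewise a homogeneous matrix of degree $j$ over $B$ raises valuations by at least $cj$. Corollary~\ref{cor:support} therefore gives $w(\Psi_{X'}(x_a))\geq0$. It also shows that
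\[
z\nabla_\lambda=z\partial_\lambda+S+(\text{a matrix of degree $1$ over $B$}),
\]
so $z\nabla_\lambda$ raises $w$ by at least $\min(\epsilon,c)$.

The $\phi_a$ generate $H^\bullet_\TT(W)$ over $\CC[\lambda]$, and $x_a\equiv\phi_a$ modulo $Q$. So any homogeneous $\alpha\in H^\bullet_\TT(W)$ is a sum $\sum c_{\bm,j,a}\,\bm\lambda^jx_a$ in $\cM$, where $\bm$ runs over monomials in $Q$, $\sigma$ and $z$, and each $\bm$ occurs finitely often. Then
\[
\Psi_{X'}(\alpha)=\sum c_{\bm,j,a}\,\bm\,(z\nabla_\lambda)^j\Psi_{X'}(x_a).
\]
Each term has valuation at least $v(\bm)$, so the sum converges in $H^\bullet(X')\otimes R$ and $w(\Psi_{X'}(\alpha))\geq0$. Thus $\Psi_{X'}$ extends continuously from $H^\bullet_\TT(W)$ to $\hM$. The extension agrees with the original map on $\cM$, coefficient by coefficient. In particular it kills $(\bS-S)\hM$.

Finally, choose indices $a$ for which the $\kappa_{X'}(\phi_a)$ form a basis. The map $\kappa_{X'}(\phi_a)\mapsto\Psi_{X'}(x_a)$ is the identity plus a matrix of degree zero over $B$ with no constant term. By \eqref{eq:key} this matrix raises $w$ by a fixed positive amount. So the map is invertible, which gives surjectivity.
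\end{proof}

\subsection{The Main Theorem}

Let $R_0$ and $R_0'$ be obtained from $R$ and $R'$ by setting $z$ and the odd $\sigma_a$ to zero. They are integral domains. Let $\FF$ be the fraction field of $R_0$; the derivations $\partial_\zeta$ and the even $\partial_{\sigma_a}$ act on it.

Write $\Lambda_Y=\CC[\![Q_Y,\tau]\!]$, with $\tau\in H^{\mathrm{even}}(Y)$, for the base ring of the big quantum cohomology $\QH(Y)=H^\bullet(Y)\otimes\Lambda_Y$. Our identification of Novikov variables, together with the mirror maps $\tau=\tau_Y-S$, defines homomorphisms
\begin{equation}
\label{eq:bases}
\Lambda_X\longrightarrow\FF\longleftarrow\Lambda_{X'}.
\end{equation}
The second of these exists by Corollary~\ref{cor:support}. Since $\tau_Y\equiv\kappa_Y(\sigma)$ and $\kappa_Y$ is surjective on $H$, the components of $\tau_Y-S$ form part of a system of formal coordinates. So both maps in \eqref{eq:bases} are injective, and our derivations span the tangent spaces of both bases. We write $\QDM(Y)_\FF$ for $H^\bullet(Y)\otimes\FF[\![z]\!]$ with the pulled-back quantum connection, including its $z$-direction.

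\begin{thm}
\label{thm:main}
Let $X$ be a smooth projective variety and let $X'$ be an adjoint model of $X$. For example, $X'$ may be any smooth variety that occurs in a minimal model program for $X$ with ample scaling. Then, after the injective base changes \eqref{eq:bases}:
\begin{enumerate}[\upshape(1)]
\item $\QH(X')\otimes\FF$ is a direct factor of the algebra $\QH(X)\otimes\FF$;
\item there is a decomposition $\QDM(X)_\FF\cong\QDM(X')_\FF\oplus\mathcal{R}$ of modules with connection, and the two summands are orthogonal for the Poincar\'e pairing of $X$.
\end{enumerate}
\end{thm}

\begin{proof}
Lemmas~\ref{lem:division} and~\ref{lem:extension} give an $R$-linear surjection
\[
\Phi\colon H^\bullet(X)\otimes R\to H^\bullet(X')\otimes R
\qquad\text{with}\qquad \Phi\circ\Psi_X=\Psi_{X'}.
\]
Both $\Psi_X$ and $\Psi_{X'}$ commute with the operators $z\nabla_\zeta$ and $z\nabla_{\sigma_a}$, and with the total degree operator $\mathrm{Gr}$. Hence so does $\Phi$. It also commutes with the connection in the $z$-direction, because
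\[
\nabla_{z\partial_z}=\mathrm{Gr}-\tfrac12\dim Y-\nabla_{c_1^\TT(W)}-\sum_a(\deg\sigma_a)\,\sigma_a\nabla_{\sigma_a}.
\]
Replacing $\tau_Y$ by $\tau_Y-S$ does not change the quantum products, and changes both connections by the same scalar. So we may continue to use $\tau_Y$. It remains to show that $\Phi$ splits over $\FF$.

Set $z$ and the odd $\sigma_a$ to zero, and let $\Phi_0$ be the resulting map. The operators $z\nabla_\lambda$ for $X$ and $X'$ become matrices $C$ and $C'$, each given by quantum multiplication by an even element. Let $\chi(\lambda)=\det(\lambda-C')$. Its coefficients lie in $R_0\cap R_0'$. The non-leading coefficients have positive $v$-valuation, because $C'$ raises $w$. They have positive $v'$-valuation, because the constant term of $C'$ is nilpotent.

At $z=0$ the operator $\bS$ commutes with $\lambda$. In a $\CC[\lambda]$-basis of $H^\bullet_\TT(W)$ it is a matrix over $\CC[\lambda][\![Q,\sigma]\!]$. Reduce its entries modulo $\chi^2$, term by term. The result converges for both valuations, and so defines an endomorphism of the finite free $(R_0\cap R_0')$-module
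\[
H^\bullet_\TT(W)\otimes_{\CC[\lambda]}(R_0\cap R_0')[\lambda]/(\chi^2).
\]
Let $P$ be the cokernel of $\bS-S$ on this module. Weierstrass division and Lemma~\ref{lem:division} give
\[
P\otimes R_0\cong\big(H^\bullet(X)\otimes R_0\big)/\chi(C)^2,
\qquad
P\otimes R_0'\cong H^\bullet(X')\otimes R_0',
\]
where for the second isomorphism we used $\chi(C')=0$. The ring $R_0\cap R_0'$ embeds in both $R_0$ and $R_0'$, so these two modules have the same generic rank.

Put $V=H^\bullet(X)\otimes\FF$. We have shown that $\chi(C)^2V$ has codimension $\dim H^\bullet(X')$ in $V$. The same is true of $\ker\Phi_0$, and $\chi(C)^2V\subset\chi(C)V\subset\ker\Phi_0$. So these three spaces are equal, and
\begin{equation}
\label{eq:Fitting}
V=\ker\chi(C)\oplus\ker\Phi_0.
\end{equation}
The two summands are ideals of $\QH(X)\otimes\FF$, and $C$ has no common eigenvalue on them.

Horizontality gives $\Phi_0(\partial_{\sigma_a}\tau_X\star y)=\partial_{\sigma_a}\tau_{X'}\star\Phi_0(y)$ for all $a$, even or odd. The vectors $\partial_{\sigma_a}\tau_X$ span $V$. As $\Phi_0$ is surjective, it follows that $\Phi_0(1)$ is a unit and that $y\mapsto\Phi_0(1)^{-1}\star\Phi_0(y)$ is a homomorphism of algebras. With \eqref{eq:Fitting}, this proves (1).

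For (2), recall that the equation $C_1Z-ZC_2=Z'$ has a unique solution $Z$ whenever $C_1$ and $C_2$ have no common eigenvalue. So, order by order in $z$, \eqref{eq:Fitting} lifts to a decomposition $V[\![z]\!]=\cV_1\oplus\cV_2$ that is stable under $z\nabla_\lambda=z\partial_\lambda+C$. For the same reason, a linear map that commutes with $z\nabla_\lambda$ vanishes if the leading terms of $z\nabla_\lambda$ on its source and target have no common eigenvalue. By flatness, this applies to the off-diagonal blocks of the other connection operators and to the pairing between $\cV_1$ and $\cV_2$. It also applies to $\Phi|_{\cV_2}$. Hence the decomposition is flat and orthogonal, and $\Phi$ maps $\cV_1$ isomorphically onto $\QDM(X')_\FF$.
\end{proof}

\begin{rmk}
The ample divisor $A$ enters only through the construction of the projective variety $W$. We make no claim about birational maps that satisfy $K_X\geq K_{X'}$ but are not of adjoint type, or about sequences of flips that do not come from a scaling.
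\end{rmk}

\subsection{Consequences}

\begin{cor}
Let $X'$ be an adjoint model of $X$. If the even big quantum cohomology of $X$ is generically semisimple, then so is that of $X'$.
\end{cor}

\begin{proof}
The maps \eqref{eq:bases} are injective, so generic semisimplicity can be tested over $\FF$. A direct factor of a semisimple algebra is semisimple.
\end{proof}

The use of the Hodge group in the next result follows \cite{KKPY,Iritani:notes}.

\begin{cor}
\label{cor:Hodge}
Let $X'$ be an adjoint model of $X$. Every simple rational Hodge structure, counted together with its Tate twists, occurs at most as often in $H^\bullet(X';\QQ)$ as in $H^\bullet(X;\QQ)$. In particular
\[
\sum_{p-q=j}h^{p,q}(X')\leq\sum_{p-q=j}h^{p,q}(X)\quad\text{for all $j$},
\qquad\text{and}\qquad
\sum_ib_i(X')\leq\sum_ib_i(X).
\]
\end{cor}

\begin{proof}
The base point $\theta$ is $G$-invariant, so $\Psi_X$ and $\Psi_{X'}$ are $G$-equivariant, and hence so is $\Phi$. Set $\sigma=0$ and $z=0$. We obtain a $G$-equivariant surjection from $H^\bullet(X)$ to $H^\bullet(X')$ over a field on which $G$ acts trivially. The group $G$ is reductive and defined over $\QQ$, so $H^\bullet(X';\QQ)$ is isomorphic to a subrepresentation of $H^\bullet(X;\QQ)$. Two simple Hodge structures are isomorphic as representations of $G$ exactly when they differ by a Tate twist.
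\end{proof}

By \S\ref{sec:Fano}, Theorem~\ref{thm:main} and both corollaries apply to every smooth birational contraction of a Fano manifold, and in particular to every smooth small modification.

\begin{thebibliography}{99}

\bibitem{ACW} D.~Abramovich, C.~Cadman, and J.~Wise. Relative and orbifold Gromov--Witten invariants. \emph{Algebr. Geom.}, 4:472--500, 2017.

\bibitem{AF} D.~Abramovich and B.~Fantechi. Orbifold techniques in degeneration formulas. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 16:519--579, 2016. Numbering as in arXiv:1103.5132.

\bibitem{AS} P.~Acosta and M.~Shoemaker. Gromov--Witten theory of toric birational transformations. \emph{Int. Math. Res. Not.}, 2020.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem{BMO} A.~Braverman, D.~Maulik, and A.~Okounkov. Quantum cohomology of the Springer resolution. \emph{Adv. Math.}, 227:421--458, 2011.

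\bibitem{CCIT:twisted} T.~Coates, A.~Corti, H.~Iritani, and H.-H. Tseng. Computing genus-zero twisted Gromov--Witten invariants. \emph{Duke Math. J.}, 147:377--438, 2009.

\bibitem{CCIT:mirror} T.~Coates, A.~Corti, H.~Iritani, and H.-H. Tseng. A mirror theorem for toric stacks. \emph{Compos. Math.}, 151:1878--1912, 2015.

\bibitem{CCIT:applications} T.~Coates, A.~Corti, H.~Iritani, and H.-H. Tseng. Some applications of the mirror theorem for toric stacks. \emph{Adv. Theor. Math. Phys.}, 23:767--802, 2019.

\bibitem{CIJ} T.~Coates, H.~Iritani, and Y.~Jiang. The Crepant Transformation Conjecture for toric complete intersections. \emph{Adv. Math.}, 329:1002--1087, 2018.

\bibitem{Givental} A.~Givental. Symplectic geometry of Frobenius structures. In \emph{Frobenius manifolds}, pages 91--112. Vieweg, 2004.

\bibitem{GW} E.~Gonz\'alez and C.~Woodward. Quantum cohomology and toric minimal model programs. \emph{Adv. Math.}, 353:591--646, 2019.

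\bibitem{GYY} Z.~Gu, S.~Yu, and T.~Y. Yu. Quantum cohomology of variations of GIT quotients and flips. arXiv:2508.15770.

\bibitem{HSY} Y.~He, A.~Sheshmani, and S.-T. Yau. Quantum periods and threefold flips. arXiv:2611.19506.

\bibitem{HLR} J.~Hu, T.-J. Li, and Y.~Ruan. Birational cobordism invariance of uniruled symplectic manifolds. \emph{Invent. Math.}, 172:231--275, 2008.

\bibitem{Iritani:shift} H.~Iritani. Shift operators and toric mirror theorem. \emph{Geom. Topol.}, 21:315--343, 2017.

\bibitem{Iritani:discrepant} H.~Iritani. Global mirrors and discrepant transformations for toric Deligne--Mumford stacks. \emph{SIGMA}, 16:032, 2020.

\bibitem{Iritani:blowups} H.~Iritani. Quantum cohomology of blowups. arXiv:2307.13555.

\bibitem{Iritani:notes} H.~Iritani. Notes on the decomposition theorem for blowups. arXiv:2604.10028.

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, and T.~Y. Yu. Birational invariants from Hodge structures and quantum multiplication. arXiv:2508.05105.

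\bibitem{Kirwan} F.~Kirwan. \emph{Cohomology of quotients in symplectic and algebraic geometry}. Princeton University Press, 1984.

\bibitem{KM} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem{LLW} Y.-P. Lee, H.-W. Lin, and C.-L. Wang. Quantum flips I: local model. arXiv:1912.03012.

\bibitem{MP} D.~Maulik and R.~Pandharipande. A topological view of Gromov--Witten theory. \emph{Topology}, 45:887--918, 2006.

\bibitem{McLean} M.~McLean. Birational Calabi--Yau manifolds have the same small quantum products. \emph{Ann. of Math. (2)}, 191:439--579, 2020.

\bibitem{OP} A.~Okounkov and R.~Pandharipande. The quantum differential equation of the Hilbert scheme of points in the plane. \emph{Transform. Groups}, 15:965--982, 2010.

\bibitem{Reid} M.~Reid. What is a flip? Lecture notes, University of Utah, 1992.

\bibitem{Thaddeus} M.~Thaddeus. Geometric invariant theory and flips. \emph{J. Amer. Math. Soc.}, 9:691--723, 1996.

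\bibitem{TY} H.-H. Tseng and F.~You. A Gromov--Witten theory for simple normal-crossing pairs without log geometry. arXiv:2008.04844.

\bibitem{Wlodarczyk} J.~W{\l}odarczyk. Birational cobordisms and factorization of birational maps. \emph{J. Algebraic Geom.}, 9:425--449, 2000.

\end{thebibliography}

\end{document}
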